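\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={17cm,25cm}]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{Conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Monotonicity and nodal lines of second Neumann eigenfunctions on symmetric convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every second Neumann eigenfunction on a centrally symmetric convex planar domain is strictly monotone in some direction, and that its nodal line is a Lipschitz graph with a universal constant. This settles the planar case of Jerison's strong form of the \textit{hot spots conjecture} and of his conjecture on nodal sets. Except for one-dimensional modes of rectangles, there is exactly one hot spot and one cold spot, and on a smooth domain these are the only critical points. The monotonicity and nodal line theorems assume neither boundary regularity nor simplicity of the eigenvalue. We obtain the same description of the extrema for the lowest antisymmetric eigenfunction of any convex domain with an axis of symmetry. We also show that every convex planar domain has exactly one affine image, up to similarity, with a double second eigenvalue. The main tool is a Courant-type theorem which couples the nodal domains of the two partial derivatives of an eigenfunction.
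\end{abstract}

{\bf Keywords:} Hot spots; Neumann eigenfunctions; Monotonicity; Nodal lines; Convex domains

{\bf 2020 Mathematics Subject Classification.} Primary: 35B38, 35J05; Secondary: 35P15, 52A10.

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded convex domain with outward unit normal $n$. We study real solutions of
\begin{equation}\label{eq:N}
\Delta u+\mu u=0\quad\text{in }\Omega,\qquad \partial_nu=0\quad\text{on }\partial\Omega .
\end{equation}
The eigenvalues are written $0=\mu_1<\mu_2\le\mu_3\le\cdots$, and a nonzero solution with $\mu=\mu_2$ is called a second Neumann eigenfunction.

Rauch's hot spots conjecture \cite{Rauch} predicts that the extrema of such a function lie on the boundary. It fails for some planar domains with holes \cite{BW} and for convex domains of high dimension \cite{dD}. Positive results were obtained by Ba\~nuelos and Burdzy \cite{BB}, by Jerison and Nadirashvili \cite{JN} for convex domains with two axes of symmetry, by Pascu \cite{Pascu} for antisymmetric eigenfunctions, by Atar and Burdzy \cite{AB} for lip domains, and by Judge and Mondal \cite{JM} for triangles. In 2026, OpenAI \cite{OpenAI} announced a proof for all smooth simply connected planar domains. Extensions to rough boundaries followed in \cite{Ban,DJYZ,Li}, and an independent proof for centrally symmetric convex domains was given in \cite{DJY}.

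These general theorems do not say how many hot spots there are, or whether the eigenfunction is monotone. Such questions were answered for triangles by Chen, Gui and Yao \cite{CGY}. For isosceles trapezoids and kites, Deng, Gui, Jiang, Yang, Yao and Zou \cite{DGJYYZ} classified the boundary critical points when $\mu_2$ is simple, and showed that the symmetry type changes at most once as the height varies. A general convex domain can have arbitrarily many hot spots on its boundary \cite{Miy}. Jerison proposed that central symmetry removes all such complexity; see \cite[Conjectures 2.1 and 2.2]{Jer}, and also \cite{JN} and \cite[Section 1.3]{CGY}.

\begin{Conjecture}[Jerison]
Let $\Omega=-\Omega$ be a bounded convex domain in $\R^d$ and let $u$ be a second Neumann eigenfunction.
\begin{enumerate}[(I)]
\item There is a direction $e$ such that $e\cdot\nabla u(z)>0$ whenever $z\in\overline\Omega$ and $|e\cdot z|<\max_{w\in\overline\Omega}e\cdot w$.
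\item In suitable coordinates, the nodal set of $u$ is the intersection of $\Omega$ with a graph whose Lipschitz constant depends only on $d$.
\end{enumerate}
\end{Conjecture}

At boundary points, (I) presupposes some regularity, because $\nabla u$ vanishes at the vertices of a convex polygon. Monotonicity was known for planar convex domains with two axes of symmetry \cite{JN} and for lip domains \cite{AB,Roh}. We prove both parts of the conjecture for $d=2$.

\subsection{Main results}

We call an eigenfunction \emph{exceptional} if it depends on only one Cartesian coordinate. In that case $\Omega$ is a rectangle. Indeed, if $u=f(y)$, then $f'(y)n_y=0$ a.e.\ on $\partial\Omega$ and the zeros of $f'$ are isolated, so $n$ is a.e.\ parallel to a coordinate axis. The conjecture is obvious for exceptional eigenfunctions.

\begin{Theorem}\label{thm1}
Let $\Omega=-\Omega$ be a bounded convex planar domain and let $u$ be any second Neumann eigenfunction. Then there is a unit vector $e$ such that
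\[
e\cdot\nabla u>0\quad\text{in }\Omega .
\]
If $u$ is not exceptional, the following also hold.
\begin{enumerate}[(1)]
\item In $\overline\Omega$, $u$ has exactly one local maximum point $p$ and one local minimum point $-p$. It is strictly monotone on both arcs of $\partial\Omega$ between them.
\item One can take for $e$ the outward normal of any supporting line at $p$.
\item If $z\in\partial\Omega\setminus\{p,-p\}$ and $\partial\Omega$ is smooth near $z$, then $\nabla u(z)\ne0$. If moreover $|e\cdot z|<e\cdot p$, then $e\cdot\nabla u(z)>0$.
\end{enumerate}
In particular, if $\partial\Omega$ is smooth, $u$ has exactly two critical points in $\overline\Omega$.
\end{Theorem}

\begin{Theorem}\label{thm2}
There is a universal constant $C$ such that, for all $\Omega$ and $u$ as in Theorem~\ref{thm1}, there are orthonormal coordinates and a $C$-Lipschitz function $\phi:\R\to\R$ with
\[
\{u=0\}\cap\Omega=\{(x,y)\in\Omega:y=\phi(x)\}.
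\]
\end{Theorem}

The proof of Theorem~\ref{thm1} also works with a single axis of symmetry.

\begin{Theorem}\label{thm3}
Let a bounded convex planar domain $\Omega$ be invariant under the reflection $\rho$ in a line, and let $G$ be one of its halves. Let $u$ be the lowest antisymmetric Neumann eigenfunction, positive in $G$, and suppose that it is not exceptional. Then $u$ has exactly one local maximum point $p$ in $\overline\Omega$, and $u$ is strictly monotone on both boundary arcs from $p$ to $\rho p$. Moreover $e\cdot\nabla u>0$ in $G$ for every outward supporting normal $e$ at $p$, and $\nabla u(z)\neq0$ at every $z\in\partial\Omega\setminus\{p,\rho p\}$ near which $\partial\Omega$ is smooth.
\end{Theorem}

Pascu \cite{Pascu} showed that the maximum in this setting lies on the boundary. Its uniqueness was known for special shapes; see \cite{AR,DGJYYZ,JN,LY}.

Double eigenvalues are handled by an estimate which also extends the unique symmetry transition of convex kites \cite[Theorem 1.2(1)]{DGJYYZ} to all convex domains.

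\begin{Theorem}\label{thm4}
Let $\Omega$ be a bounded convex planar domain.
\begin{enumerate}[(1)]
\item There is an invertible linear map $T$ such that $\mu_2(T\Omega)$ has multiplicity two. If $T'$ is invertible and $T'T^{-1}$ is not a similarity, then $\mu_2(T'\Omega)$ is simple.
\item Let $\Omega$ be symmetric about the $x$-axis and put $\Omega_h=\{(x,hy):(x,y)\in\Omega\}$. There is exactly one $h_*>0$ for which $\mu_2(\Omega_{h_*})$ is double. The second eigenfunction of $\Omega_h$ is symmetric for $h<h_*$ and antisymmetric for $h>h_*$.
\end{enumerate}
\end{Theorem}

For triangles, (1) is the known fact that only the equilateral triangle has a double second eigenvalue \cite{AB,Siu}.

\subsection{Sketch of the proofs}

The proofs do not rely on any earlier hot spots theorem.

\medskip\noindent\textbf{1. A Courant-type theorem for the gradient.}
Rohleder \cite{Roh} observed that $\nabla u$ minimizes a quadratic form on vector fields tangent to the boundary, and applied this to lip domains. We test his principle with fields $(u_x\one_U,u_y\one_V)$, where $U$ and $V$ are unions of nodal domains of $u_x$ and $u_y$. It follows that these nodal domains form a connected graph when two of them are joined along each boundary arc that they share.

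\medskip\noindent\textbf{2. Counting on the quotient.}
After dividing by the symmetry, the line containing $\nabla u$ turns through only $\pi$ along the boundary. If $u|_{\partial\Omega}$ had a positive local minimum, then in coordinates adapted to that point the graph would have $N$ edges and at least $N+2$ vertices, which is impossible. This gives monotonicity on analytic domains. Approximation gives weak monotonicity in general, and a second use of the same test fields makes it strict.

\medskip\noindent\textbf{3. Double eigenvalues and nodal lines.}
The test functions $yu$ and $u_y$ were used in \cite[Section 4]{DGJYYZ} at the transition height of a kite. We show that they give an energy estimate on every convex domain. It implies that any element of a double eigenspace is a limit of simple eigenfunctions of nearby affine images. Finally, Theorem~\ref{thm2} follows from Theorem~\ref{thm1} by compactness and the boundary Harnack principle.

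\subsection{Outline of the paper}

Section~\ref{s2} contains background results. Theorem~\ref{thm4} is proved in Section~\ref{s3}, and the Courant-type theorem in Section~\ref{s4}. Theorems~\ref{thm1} and~\ref{thm3} are proved in Section~\ref{s5}, and Theorem~\ref{thm2} in Section~\ref{s6}.

\section{Preliminaries}\label{s2}

We write $\lambda_1(D)$ for the first Dirichlet eigenvalue of $D$. We freely use Courant's theorem, the Hopf lemma and P\'olya's inequality $\mu_2(\Omega)<\lambda_1(\Omega)$ \cite{Pol}. In the first three lemmas all domains are bounded, convex and planar.

\begin{Lemma}[see {\cite[Sections 3.1--3.2]{Gri}}]\label{H2}
Every Dirichlet or Neumann eigenfunction $w$ belongs to $H^2(\Omega)$ and satisfies $\|D^2w\|_2\le\|\Delta w\|_2$. Equivalently, in any orthonormal coordinates,
$\int_\Omega|\nabla w_y|^2\le\int_\Omega w_{yy}\Delta w$.
\end{Lemma}

Thus a Neumann eigenfunction $u$ is continuous on $\overline\Omega$ and absolutely continuous on $\partial\Omega$. The trace of $\nabla u$ is $g\,t$, where $t$ is the counterclockwise unit tangent and $g$ is the arclength derivative of $u|_{\partial\Omega}$.

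\begin{Lemma}[see {\cite[Section 2.3]{Hen}}]\label{stab}
If $\Omega_k\to\Omega$ in the Hausdorff distance, then $\mu_2(\Omega_k)\to\mu_2(\Omega)$. Normalized second eigenfunctions $u_k$ have a subsequence converging in $C^\infty_{\rm loc}(\Omega)$ to a normalized second eigenfunction $u$, and $u_k(z_k)\to u(z)$ whenever $\overline{\Omega}_k\ni z_k\to z$. If the domains share an axis of symmetry, the same holds for the lowest antisymmetric eigenpairs.
\end{Lemma}

Here convergence up to the boundary follows from Lemma~\ref{H2} and the Sobolev embedding, which give a uniform H\"older bound.

\begin{Lemma}[see {\cite[Section 2]{DJY}}]\label{grad}
Every solution of \eqref{eq:N} satisfies $\|\nabla u\|_\infty\le\sqrt\mu\,\|u\|_\infty$.
\end{Lemma}

\begin{Lemma}[Caffarelli \cite{Caf}]\label{caf}
Let $0\le v\in H^2$ solve $\Delta v=f\one_{\{v>0\}}$ in a disk, where $f$ is positive and $C^1$. If $\{v=0\}$ has positive lower density at a point of $\partial\{v>0\}$, then near this point $\partial\{v>0\}$ is a $C^1$ curve and $v|_{\{v>0\}}$ is $C^2$ up to it.
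\end{Lemma}

A \emph{nodal domain} of a continuous function $f$ is a component of $\{f\ne0\}$. We say that it \emph{reaches} a boundary point $w$ if it contains a path tending to $w$.

\begin{Lemma}\label{planar}
Let $f$ be continuous in a Jordan domain. Take a nonempty finite set of boundary points, and for each of them a nodal domain reaching it. If the resulting cyclic sequence of signs has $2j$ changes, then at least $j+1$ of these nodal domains are distinct.
\end{Lemma}
\begin{proof}
This is clear for $j\le1$. For $j\ge2$, discard points until $2j$ alternating ones remain, and group them by nodal domain. By the Jordan curve theorem no two groups interlace. Hence some group consists of consecutive points, and so of a single point. Remove this point and one neighbor, and use induction.
\end{proof}

The last lemma is a standard consequence of the boundary Harnack principle \cite{CFMS}.

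\begin{Lemma}\label{bhp}
Let $\Omega$ be convex, $z\in\partial\Omega$, $0\le\mu r^2\le1$ and $B_{\kappa r}(A)\subset\Omega\cap B_r(z)$. Let $\psi\in H^1(\Omega\cap B_{2r}(z))$ solve $\Delta\psi+\mu\psi=0$ and have nonnegative trace on $\partial\Omega\cap B_{2r}(z)$. There is $C=C(\kappa)$ such that
\[
\psi(A)\ge Cr^{-1}\|\psi^-\|_{L^2(\Omega\cap B_{2r}(z))}\quad\Longrightarrow\quad\psi\ge0\ \text{ in }\Omega\cap B_{\kappa r/4}(z).
\]
\end{Lemma}
\begin{proof}
The zero extension of $\psi^-$ is a subsolution in $B_{2r}(z)$, so $m:=\sup_{B_r(z)}\psi^-\le Cr^{-1}\|\psi^-\|_2$. The Lipschitz character of $D=\Omega\cap B_r(z)$ is controlled by $\kappa$. Division by the Bessel function $J_0(\sqrt\mu\,|\cdot-z|)$ turns the equation in $D$ into a uniformly elliptic one in divergence form. Write $\psi=h_+-h_-$, where $h_\pm\ge0$ are the solutions in $D$ with traces $\psi^\pm$, and let $\mathcal G$ be the Green function of $D$ with pole $A$. Harnack's inequality and the maximum principle give $h_+\ge c\,h_+(A)\mathcal G\ge c\,\psi(A)\mathcal G$ outside $B_{\kappa r/2}(A)$. Since $h_-\le Cm$ and $h_-=0$ on $\partial\Omega\cap B_r(z)$, the boundary Harnack principle gives $h_-\le Cm\,\mathcal G$ in $D\cap B_{\kappa r/4}(z)$.
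\end{proof}

\section{Symmetry and multiplicity on convex domains}\label{s3}

In this section $\Omega$ is any bounded convex planar domain, $\mu=\mu_2(\Omega)$, and $\mathcal E$ is the eigenspace of $\mu$. We write $\av f$ for the mean of $f$ over $\Omega$, $\Var f=\av{f^2}-\av f^2$, and $\xi(u)=\av{\nabla u}$. We call $u$ normalized if $\av{u^2}=1$.

\begin{Lemma}\label{energy}
For every normalized $u\in\mathcal E$ and every unit vector $e$,
\[
8\av{(\partial_eu)^2}\le\mu+9\,(e\cdot\xi(u))^2 .
\]
\end{Lemma}
\begin{proof}
Take $e$ as the $y$-direction and put $E=\av{u_y^2}$, $H=-\av{uu_{yy}}$ and $s=\av{u_y}$. Testing \eqref{eq:N} with $y$ gives $s=\mu\av{yu}$. The form
\[
\mathcal B(f_1,f_2)=\av{\nabla f_1\cdot\nabla f_2}-\mu\av{f_1f_2}+\mu\av{f_1}\av{f_2}
\]
is nonnegative on $H^1(\Omega)$. Testing \eqref{eq:N} with $yf$ gives $\mathcal B(yu,f)=\av{uf_y-u_yf}+s\av f$. Set $w=H-E+s^2$. Then
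\[
\mathcal B(yu,yu)=1+\frac{s^2}{\mu},\qquad
\mathcal B(yu,u_y)=-w-2(E-s^2),\qquad
0\le\mathcal B(u_y,u_y)\le\mu w,
\]
where the last inequality is Lemma~\ref{H2}. By the Cauchy--Schwarz inequality,
\[
w+2(E-s^2)\le\sqrt{(\mu+s^2)w}\le w+\tfrac14(\mu+s^2),
\]
which is the assertion.
\end{proof}

\begin{Corollary}\label{cov}
\begin{enumerate}[(1)]
\item The map $\xi:\mathcal E\to\R^2$ is injective. Hence $\dim\mathcal E\le2$, and if $\Omega=-\Omega$ every $u\in\mathcal E$ is odd.
\item For every unit vector $e$ we have $\mu\Var(e\cdot z)\le1$. If $e\in\xi(\mathcal E)$, then $\mu\Var(e\cdot z)\ge2/3$.
\item If $\dim\mathcal E=2$, then for every unit vector $e$ some normalized $u\in\mathcal E$ satisfies $\av{(\partial_eu)^2}\le\mu/8$.
\end{enumerate}
\end{Corollary}
\begin{proof}
Adding Lemma~\ref{energy} for two orthogonal directions gives $|\xi(u)|^2\ge2\mu/3$ for normalized $u$. Since $\xi$ vanishes on even functions, (1) follows. The upper bound in (2) is Poincar\'e's inequality. For $e=\xi(u)/|\xi(u)|$ we have $|\xi(u)|^2=\mu^2\av{u\,e\cdot z}^2\le\mu^2\Var(e\cdot z)$, which gives the lower bound. For (3), choose $u$ with $e\cdot\xi(u)=0$.
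\end{proof}

The injectivity in (1) is due to Klartag \cite{Kla}; for the oddness see also \cite{Ken}.

Let $A$ be a positive definite symmetric matrix. After a change of variables, the Neumann problem on $A^{-1/2}\Omega$ is the eigenvalue problem for the form $\av{A\nabla f\cdot\nabla f}$ on $H^1(\Omega)$. This form depends analytically on $A$.

\begin{Lemma}\label{select}
Every $u\in\mathcal E$ is a limit, in the sense of Lemma~\ref{stab}, of second eigenfunctions of domains $T_k\Omega$, where the linear maps $T_k$ tend to $I$ and $\mu_2(T_k\Omega)$ is simple.
\end{Lemma}
\begin{proof}
We may assume $\dim\mathcal E=2$. To a symmetric matrix $B$ associate the form $\beta_B(v,w)=\av{B\nabla v\cdot\nabla w}$ on $\mathcal E$. Suppose $\beta_B=0$, and choose coordinates in which $B=\operatorname{diag}(b_1,b_2)$. Then $(b_1,b_2)$ is orthogonal to $(\av{v_x^2},\av{v_y^2})$ for all $v\in\mathcal E$. These vectors span $\R^2$ by Corollary~\ref{cov}(3), so $B=0$. By dimension, every symmetric form on $\mathcal E$ is therefore some $\beta_B$.

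Choose $B$ so that $\beta_B$ is nonnegative with kernel $\R u$. By first-order perturbation theory \cite[Chapter VII]{Kato}, the second eigenvalue for $A=I+\varepsilon B$ is simple for small $\varepsilon>0$, and its eigenspace tends to $\R u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
(1) For existence, apply a linear map so that $\Var(e\cdot z)=1$ for all unit $e$. For positive definite $A$ with trace one, put $m(A)=\mu_2(A^{-1/2}\Omega)$. Linear test functions show that $m(A)$ is at most the least eigenvalue of $A$, while $m(I/2)\ge1/3$ by Corollary~\ref{cov}(2). So $m$ attains its maximum at some $A\ge I/3$. Suppose that $m(A)$ is simple, with normalized eigenfunction $f$ on $\Omega$. The first variation in $A$ gives $\av{\nabla f\otimes\nabla f}=m(A)I$. The corresponding eigenfunction $u$ of $A^{-1/2}\Omega$ then has $\av{\nabla u\otimes\nabla u}=m(A)A\ge m(A)I/3$. This contradicts Lemma~\ref{energy} for $e\perp\xi(u)$.

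For uniqueness, by the singular value decomposition it suffices to exclude that both $\mu$ and the second eigenvalue $\mu'$ of the form $\av{f_x^2+\tau f_y^2}$ are double for some $\tau>1$. Suppose they are. By Corollary~\ref{cov}(2), both $\Var x/\Var y$ and $\tau\Var x/\Var y$ lie in $[2/3,3/2]$, so $\tau\le9/4$. By Corollary~\ref{cov}(3), the two problems have normalized eigenfunctions $u$ and $v$ with $\av{u_y^2}\le\mu/8$ and $\av{v_x^2}\le\mu'/8$. Using each as a test function for the other problem, we get
\[
\mu'\le\frac{7+\tau}{8}\,\mu,\qquad \mu\le\frac{7+\tau}{8\tau}\,\mu'.
\]
Hence $(\tau-1)(\tau-49)\ge0$, a contradiction.

(2) Let $H_s$ and $H_a$ be the sets of $h$ for which $\Omega_h$ has a symmetric, respectively antisymmetric, second eigenfunction. They cover $(0,\infty)$ and are closed by Lemma~\ref{stab}. The vector $\xi(u)$ is horizontal in the first case and vertical in the second. By Corollary~\ref{cov}(2), the ratio $h^2\Var y/\Var x$, with variances taken on $\Omega$, is at most $3/2$ on $H_s$ and at least $2/3$ on $H_a$. So small $h$ lie only in $H_s$ and large $h$ only in $H_a$. The two sets must meet, say at $h_*$, and by (1) the eigenvalue is simple for all $h\ne h_*$. Connectedness now gives $H_s=(0,h_*]$ and $H_a=[h_*,\infty)$.
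\end{proof}

\section{Nodal domains of the partial derivatives}\label{s4}

In this section and the next, $\Omega$ is bounded and convex, $0\in\Omega$ and $\rho\Omega=\Omega$. We treat two cases together.
\begin{enumerate}
\item[(C)] $\rho z=-z$, $G=\Omega$, $\lambda=\mu_2(\Omega)$, and $u$ is a second eigenfunction.
\item[(A)] $\rho$ is the reflection in a line through $0$, $G$ is a half of $\Omega$, and $(\lambda,u)$ is the lowest antisymmetric eigenpair, with $u>0$ in $G$. The unit normal of the axis pointing into $G$ is denoted by $\nu$.
\end{enumerate}
In both cases $u\circ\rho=-u$, the function $u$ has exactly two nodal domains, and
\begin{equation}\label{eq:lam}
\lambda\le\lambda_1(\Omega),\qquad\lambda<\lambda_1(G).
\end{equation}
In case (C) this is P\'olya's inequality. In case (A), let $w$ be the first Dirichlet eigenfunction of $\Omega$. Then $\partial_\nu w$ is antisymmetric, and by Lemma~\ref{H2} its Rayleigh quotient is at most $\lambda_1(\Omega)<\lambda_1(G)$.

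From now on $(x,y)$ are arbitrary orthonormal coordinates, not necessarily aligned with the axis.

\begin{Lemma}\label{trace}
Let $f$ be a directional derivative of $u$, and let $U$ be a union of nodal domains of $f$ in $G$. Then $f\one_U\in H^1(G)$, with gradient $\one_U\nabla f$. Almost every $w\in\partial G$ at which the trace of $f$ is nonzero is reached by a nodal domain $D_w$ of the same sign, and the trace of $f\one_U$ at $w$ is $f(w)$ if $D_w\subset U$. Elsewhere this trace is zero. If $U\neq\varnothing$, the trace is not identically zero.
\end{Lemma}
\begin{proof}
The function $f\one_U$ is locally Lipschitz with the stated gradient, so it lies in $H^1(G)$. Its trace, like that of $f$, is a.e.\ the limit along segments issuing from a fixed point of $G$. Take for $D_w$ the nodal domain containing the end of the segment to $w$. If $f\one_U\in H^1_0(G)$, then testing $\Delta f+\lambda f=0$ with it and using \eqref{eq:lam} gives $f\one_U=0$.
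\end{proof}

Call $Y\in H^1(G;\R^2)$ \emph{admissible} if $Y\cdot n=0$ on $\partial G\cap\partial\Omega$ and, in case (A), $Y$ is parallel to $\nu$ on the axis. The field $\nabla u$ is admissible. The next lemma is Rohleder's variational principle \cite{Roh}; see \cite{AR} for mixed problems. We include its short proof.

\begin{Lemma}\label{vector}
Every admissible field satisfies
\[
Q(Y):=\int_G\bigl[(\dv Y)^2+(\curl Y)^2-\lambda|Y|^2\bigr]\ge0 .
\]
\end{Lemma}
\begin{proof}
In case (A), extend $Y$ by $Y(\rho z)=-\rho Y(z)$. This is an $H^1$ field on $\Omega$, tangent to $\partial\Omega$, with antisymmetric divergence. Let $\varphi$ be the mean-zero Neumann solution of $\Delta\varphi=\dv Y$ in $\Omega$. In both cases $\lambda\|\varphi\|_2^2\le\|\nabla\varphi\|_2^2=-\int\varphi\dv Y$, so $\lambda\|\nabla\varphi\|_2^2\le\|\dv Y\|_2^2$. Since $\Omega$ is simply connected, $Y-\nabla\varphi=\nabla^\perp\chi$ with $\chi\in H^1_0(\Omega)$, and this field is orthogonal to $\nabla\varphi$. In the same way $\lambda_1(\Omega)\|\nabla\chi\|_2^2\le\|\curl Y\|_2^2$. Add the two inequalities and use \eqref{eq:lam}.
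\end{proof}

We can now prove the main tool of the paper.

\begin{Proposition}\label{split}
Let $U$ and $V$ be unions of nodal domains in $G$ of $u_x$ and $u_y$, respectively, and put $Y=(u_x\one_U,u_y\one_V)$. Suppose that at almost every point of $\partial G$ the trace of $Y$ is either $0$ or $\nabla u$. Then $U$ is empty or contains all nodal domains of $u_x$, and $V$ is empty or contains all nodal domains of $u_y$.
\end{Proposition}
\begin{proof}
First, if $f_1,f_2\in H^1(G)$ and the product of their traces vanishes, then
\begin{equation}\label{eq:jac}
\int_G\det(\nabla f_1,\nabla f_2)=0 .
\end{equation}
Indeed, by splitting into positive and negative parts we may assume $f_1,f_2\ge0$. Then $f_0=\min\{f_1,f_2\}\in H^1_0(G)$. The integrand equals $\det(\nabla f_0,\nabla(f_2-f_1))$ a.e., and this has integral zero.

Write $a=\one_U$ and $b=\one_V$. By hypothesis, \eqref{eq:jac} applies to the pairs $(au_x,(1-b)u_y)$ and $((1-a)u_x,bu_y)$. Adding the two identities gives
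\[
\int_G(a-b)^2\det D^2u=0 .
\]
We have $\dv Y=au_{xx}+bu_{yy}$ and $\curl Y=(b-a)u_{xy}$. Checking the four possible values of $(a,b)$ gives
\[
(\dv Y)^2+(\curl Y)^2=\Delta u\,\dv Y-(a-b)^2\det D^2u .
\]
The field $Y$ is admissible, and $u=0$ on the axis in case (A). Hence
\[
\int_G\Delta u\,\dv Y=-\lambda\int_Gu\dv Y=\lambda\int_G\nabla u\cdot Y=\lambda\int_G|Y|^2 .
\]
Thus $Q(Y)=0$, and $Y$ minimizes $Q$ by Lemma~\ref{vector}. Compactly supported variations give $\Delta Y+\lambda Y=0$, so $Y$ is real analytic in $G$. If $U\ne\varnothing$, then $u_x\one_U$ agrees with $u_x$ on an open set, and hence everywhere. The same applies to $V$.
\end{proof}

We shall count nodal domains on the quotient $\widehat G$ of $\Omega$ by the symmetry. In case (A), put $\widehat G=G$. In case (C), put $\widehat G=\{\zeta^2:\zeta\in\Omega\}\subset\mathbb C$. The components of $\nabla u$ are even in that case, so we regard $u_x$ and $u_y$ as functions on $\widehat G$. In both cases $\widehat G$ is a Jordan domain. By taking preimages, Lemma~\ref{trace} and Proposition~\ref{split} apply to nodal domains in $\widehat G$.

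\section{Distribution of critical points}\label{s5}

Suppose that $\partial\Omega$ is smooth near $z\in\partial\Omega$ and that $\nabla u(z)=0$. Differentiating $\nabla u=g\,t$ along the boundary and using the equation, we find at $z$
\begin{equation}\label{eq:hess}
D^2u(t,t)=g',\qquad D^2u(t,n)=0,\qquad D^2u(n,n)=-\lambda u-g' .
\end{equation}
If also $g'(z)=0$, then
\begin{equation}\label{eq:normal}
\nabla u(z-sn)=\lambda u(z)\,s\,n+o(s)\qquad\text{as }s\downarrow0,\quad n=n(z).
\end{equation}

\begin{Lemma}\label{nonzero}
If $\partial\Omega$ is smooth near $z\in\partial\Omega$ and $\nabla u(z)=0$, then $u(z)\neq0$.
\end{Lemma}
\begin{proof}
Suppose $u(z)=0$. Flatten the boundary conformally and reflect evenly. By the Hartman--Wintner theorem \cite{HW}, $u=cr^k\cos k\vartheta+o(r^k)$ with $c\ne0$ and $k\ge2$. So three arcs enter $\Omega$ from $z$ on which $u$ has alternating signs. As $u$ has two nodal domains, the outer arcs lie in the same one. Joining them in it gives a Jordan curve in $\Omega\cup\{z\}$ that encloses the other nodal domain. Hence $u$ does not change sign on $\partial\Omega$, and $u\circ\rho=-u$ forces $u=0$ there. Then $u\in H^1_0(G)$, contrary to \eqref{eq:lam}.
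\end{proof}

Our first aim is the following weak monotonicity property.
\begin{enumerate}
\item[(M)] There is $p\in\partial\Omega$ such that $u$ is nonincreasing along both arcs of $\partial\Omega$ from $p$ to $\rho p$, and $u(p)>0$.
\end{enumerate}

\subsection{Analytic domains}

\begin{Proposition}\label{analytic}
If $\partial\Omega$ is real analytic with positive curvature, then {\rm(M)} holds.
\end{Proposition}
\begin{proof}
The function $u$ is analytic up to the boundary. It vanishes somewhere on $\partial\Omega$, so $g\not\equiv0$ by Lemma~\ref{nonzero}, and $g$ has finitely many zeros. In case (A), $\nabla u\ne0$ on the closed axis segment, by the Hopf lemma and Lemma~\ref{nonzero}.

We claim that $u|_{\partial\Omega}$ has no local minimum point $z_0$ with $u(z_0)>0$. Suppose it has one. Then $z_0\in\partial G$. Choose the coordinates so that $t(z_0)=(1,0)$ and $n(z_0)=(0,-1)$.

For $w\in\partial\widehat G$, let $\ell(w)$ be the line $\R t$ if $w$ comes from $\partial\Omega$, and the line $\R\nu$ if $w$ lies on the axis. Then $\nabla u(w)\in\ell(w)$. As $w$ goes once around $\partial\widehat G$, the line $\ell$ turns continuously and monotonically through the angle $\pi$, and it is stationary only on the axis. Therefore the zero set of $u_xu_y$ on $\partial\widehat G$ has the following components:
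\begin{itemize}
\item the point $z_0$, which is the only point where $\ell$ is horizontal;
\item the set $S$ where $\ell$ is vertical, which is a point or the closed axis segment;
\item finitely many further zeros of $g$.
\end{itemize}
Let $N\ge2$ be the number of components. Their complement consists of $N$ open arcs. Each arc borders exactly one nodal domain of $u_x$ and one of $u_y$. Let $N_x$ and $N_y$ be the numbers of nodal domains of $u_x$ and $u_y$ in $\widehat G$.

\emph{Upper bound.} Form a graph whose vertices are these nodal domains, with one edge for each arc, joining the two domains that it borders. Take a connected component containing an edge, and let $U$ and $V$ be the unions of its vertices of the two kinds. On each arc, $Y=(u_x\one_U,u_y\one_V)$ equals $0$ or $\nabla u$. This also holds on $S$, where $u_x=0$. By Proposition~\ref{split} the component is the whole graph. A connected graph with $N$ edges has at most $N+1$ vertices, so
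\begin{equation}\label{eq:upper}
N_x+N_y\le N+1 .
\end{equation}

\emph{Lower bound.} We apply Lemma~\ref{planar} to $u_x$ and to $u_y$. We use one point on each arc, and in addition some zeros of $g$, approached along the inward normal. For each of the $N$ components we count the sign changes of both functions between the two adjacent arcs.

At $z_0$, $g$ changes from negative to positive. So $u_x=gt_x$ changes sign, while $u_y=gt_y$ is positive on both adjacent arcs. By \eqref{eq:hess}, $u_{yy}(z_0)=-\lambda u(z_0)-g'(z_0)<0$. Thus $u_y<0$ on the inward normal near $z_0$. This gives three changes.

Across $S$ the slope of $\ell$ changes sign, and hence so does $u_xu_y$. This gives at least one change.

Let $z$ be one of the further zeros of $g$, so that $t_xt_y\ne0$ at $z$. If $g$ changes sign at $z$, so do both $u_x$ and $u_y$. Otherwise $g'(z)=0$, and each of $u_x,u_y$ has the same sign on the two adjacent arcs. By \eqref{eq:normal} and Lemma~\ref{nonzero}, on the inward normal $u_xu_y$ has the sign of $n_xn_y=-t_xt_y$. So one of the two functions has the opposite sign there. In either case we get two changes.

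The total is at least $3+1+2(N-2)=2N$. Lemma~\ref{planar} gives $N_x+N_y\ge N+2$, contradicting \eqref{eq:upper}. This proves the claim.

By the claim and Lemma~\ref{nonzero}, all local minima of $u|_{\partial\Omega}$ are negative. By symmetry, all local maxima are positive. Two local maxima would thus produce four sign changes of $u$ on $\partial\Omega$, and three nodal domains by Lemma~\ref{planar}. Hence there is one local maximum point $p$ and one local minimum point, which is $\rho p$.
\end{proof}

\subsection{General convex domains}

\begin{Proposition}\label{weak}
Property {\rm(M)} holds for every $\Omega$ and $u$ in cases {\rm(C)} and {\rm(A)}. If $u$ is not exceptional, then $\partial_eu>0$ in $G$ for every outward supporting normal $e$ at $p$.
\end{Proposition}
\begin{proof}
Parametrize boundaries by the polar angle. Under the convergence of Lemma~\ref{stab} the boundary values converge uniformly, and their limit is not identically zero by \eqref{eq:lam}. So (M) passes to such limits. Convolving the support function of $\Omega$ with the heat kernel of the circle, we approximate $\Omega$ by $\rho$-invariant analytic domains of positive curvature. Proposition~\ref{analytic} then gives (M) whenever $u$ is unique up to a factor. This covers case (A), and case (C) when $\mu_2$ is simple. Lemma~\ref{select} gives the remaining case, since linear maps preserve central symmetry.

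Write $e=(\sin\alpha,-\cos\alpha)$ and order the arc $\partial\widehat G\setminus\{p\}$ counterclockwise. We claim that on this arc
\begin{equation}\label{eq:theta}
\nabla u=|\nabla u|(\cos\theta,\sin\theta)\ \text{ a.e.},\qquad\text{with $\theta$ nondecreasing and }\alpha-\pi\le\theta\le\alpha .
\end{equation}
In case (C), identify the arc with the counterclockwise arc of $\partial\Omega$ from $-p$ to $p$. There $g\ge0$, and we take for $\theta$ the angle of $t$. In case (A), let $\theta_0$ be the angle of $\nu$. On $\partial G\cap\partial\Omega$ the angle of $t$ is nondecreasing with values in $[\theta_0,\theta_0+\pi]$, and it passes $\alpha$ at $p$. We take for $\theta$ this angle minus $\pi$ from $p$ to the axis, then $\theta_0$ on the axis, and the angle of $t$ from the axis back to $p$. This proves \eqref{eq:theta}.

The trace of $\partial_eu$ is therefore $|\nabla u|\sin(\alpha-\theta)\ge0$. By Lemma~\ref{trace}, $\partial_eu$ has no negative nodal domain. By the strong maximum principle it is positive, unless it vanishes identically, in which case $u$ is exceptional.
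\end{proof}

\subsection{Strict monotonicity on the boundary}

Assume that $u$ is not exceptional, and fix $p$ and $e$ as above. Let $q\ne p$ be a point of $\partial\Omega$ with $u(q)>0$, near which $\partial\Omega$ is $C^1$. After reflecting the plane if necessary, $q$ lies on the counterclockwise arc from $\rho p$ to $p$. We choose coordinates in which $t(q)=(1,0)$ and $n(q)=(0,-1)$, and normalize \eqref{eq:theta} by $\theta(q)=0$.

\begin{Lemma}\label{local}
Suppose that $e\cdot n(q)\ge0$, and that a positive nodal domain of $u_x$ reaches a boundary point strictly between $q$ and $p$. Then $u_x\ge0$ near $q$ in $\Omega$.
\end{Lemma}
\begin{proof}
Let $I_-$ and $I_+$ be the open arcs of $\partial\widehat G\setminus\{p\}$ before and after $q$. We have $0\le\alpha\le\pi$ and $\cos\alpha=e\cdot n(q)\ge0$. Hence $-\pi\le\theta\le0$ on $I_-$ and $0\le\theta\le\pi/2$ on $I_+$.

Let $U\neq\varnothing$ be the union of the positive nodal domains of $u_x$ in $\widehat G$ that reach a point of $I_+$, and let $V=\{u_y>0\}$. By Lemma~\ref{trace}, $Y=(u_x\one_U,u_y\one_V)$ has trace $\nabla u$ on $I_+$, and its second component has trace zero on $I_-$. If the first component also has trace zero on $I_-$, then Proposition~\ref{split} gives $u_x=u_x\one_U\ge0$ everywhere.

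Otherwise some component of $U$ reaches a point $w_-\in I_-$ at which the trace of $u_x$ is positive, so that $\theta(w_-)>-\pi/2$. This component contains a crosscut from $w_-$ to a point $w_+\in I_+$. Together with the boundary arc from $w_-$ through $q$ to $w_+$, the crosscut bounds a Jordan domain $W\subset\widehat G$. On that arc $|\theta|\le\pi/2$, so the trace of $u_x$ is nonnegative. A negative nodal domain of $u_x$ meeting $W$ would lie in $W$ and have zero trace, contrary to Lemma~\ref{trace}. Thus $u_x\ge0$ in $W$.
\end{proof}

\begin{Lemma}\label{noarc}
The function $u$ is not constant on any open arc of $\partial\Omega$.
\end{Lemma}
\begin{proof}
Suppose $u=c$ on an open arc $\gamma$, so that $\nabla u$ has zero trace there. If $c=0$, the zero extension of $u$ solves the equation across $\gamma$, and $u\equiv0$. So by symmetry we may assume $c>0$. If $\gamma$ contained a segment, say in $\{y=y_0\}$, the same argument would give $u\equiv c\cos(\sqrt\lambda(y-y_0))$, which is exceptional. Thus $\gamma$ contains no segment. After shrinking it, we may assume that $p\notin\gamma$ and that $\gamma$ is a Lipschitz graph in the direction $e$.

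In a small disk $B$ centered on $\gamma$, put $v=(c-u)\one_\Omega$. Then $v\in H^2(B)$ and $\Delta v=\lambda(c-v)\one_\Omega\ge0$. Since $\partial_eu>0$, $v$ has a strict sign in $\Omega\cap B$. The sign is positive if $e$ points out of $\Omega$ along $\gamma$, and negative otherwise. A nonzero subharmonic function cannot be nonpositive and vanish on an open set, so the first alternative holds.

Now $v\in C^1(B)$ because $\Delta v$ is bounded, and $\{v=0\}=B\setminus\Omega$ has lower density at least $1/2$ on $\gamma$. By Lemma~\ref{caf}, $\gamma\cap B$ is $C^1$ and $u$ is $C^2$ up to it. Since $\nabla u=0$ there, $D^2u=-\lambda c\,n\otimes n$, and \eqref{eq:normal} holds at every $z\in\gamma\cap B$.

Fix $q\in\gamma\cap B$ and use the coordinates above. We have $e\cdot n(q)>0$. As $\gamma$ contains no segment, $n_x>0$ just after $q$ and $n_x<0$ just before $q$. By \eqref{eq:normal}, the first fact verifies the hypothesis of Lemma~\ref{local}, and the second contradicts its conclusion.
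\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm3}]
An exceptional second eigenfunction is a half period of a sine on a rectangle, and is strictly monotone. Let $u$ be nonexceptional. Proposition~\ref{weak} gives $\partial_eu>0$ in $G$. Together with the Hopf lemma on the axis in case (A), this shows that $u$ has no interior critical point. By (M) and Lemma~\ref{noarc}, $u$ is strictly monotone on both boundary arcs. Hence $p$ and $\rho p$ are its only local extremum points in $\overline\Omega$.

Suppose that $\partial\Omega$ is smooth near $q\ne p,\rho p$ and that $\nabla u(q)=0$. By Lemma~\ref{nonzero} and symmetry, we may assume $u(q)>0$ and use the coordinates of Lemma~\ref{local}. Since $g\ge0$ near $q$, we have $g'(q)=0$. Then \eqref{eq:normal} and $\partial_eu>0$ give $e\cdot n(q)\ge0$. By strict monotonicity, $u_x=gt_x>0$ at some boundary points just after $q$. Lemma~\ref{local} now gives $u_x\ge0$ near $q$. As $u_x(q)=0$ and $u_x\not\equiv0$, the Hopf lemma yields $u_{xy}(q)>0$. This contradicts \eqref{eq:hess}, so $\nabla u(q)\ne0$.

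Finally, in case (C), let $|e\cdot q|<e\cdot p$ at such a smooth point. Then $n(q)\ne\pm e$, so $e\cdot\nabla u(q)=g(q)\,e\cdot t(q)$ is nonzero. By continuity it is positive.
\end{proof}

\section{The nodal line}\label{s6}

Let $\Omega=-\Omega$ and let $u$ be a second eigenfunction. By Theorem~\ref{thm1} its nodal set is a smooth curve without closed components. Since $u$ is odd and has two nodal domains, this curve is a single arc through $0$.

Suppose that two linearly independent vectors $b_1,b_2$ satisfy
\begin{equation}\label{eq:cone}
b_1\cdot\nabla u\ge0,\qquad b_2\cdot\nabla u\ge0\qquad\text{on }\{u=0\}\cap\Omega .
\end{equation}
Take the $y$-axis along their bisector. The arc is then a graph over an interval, with a Lipschitz constant depending only on the angle between $b_1$ and $b_2$. Continue it from each endpoint along the ray pointing away from $0$. These rays do not meet $\Omega$, and they do not increase the Lipschitz constant. So \eqref{eq:cone} gives the conclusion of Theorem~\ref{thm2} with a constant depending only on $b_1,b_2$.

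To obtain \eqref{eq:cone} by compactness, we first identify the possible limits.

\begin{Lemma}\label{limit}
Let $(\Omega_k,u_k)$ be as in Theorem~\ref{thm1}, normalized by a similarity and a scalar factor so that
\[
B_1(0)\subset\Omega_k\subset\{|y|<1\},\qquad\|\nabla u_k\|_\infty=1 .
\]
A subsequence converges on bounded sets, in the sense of Lemma~\ref{stab}, to a pair $(\Omega_\infty,u_\infty)$. Either $\Omega_\infty$ is bounded and $u_\infty$ is a second eigenfunction, or $\Omega_\infty=\{|y|<1\}$ and $u_\infty=c_0x$ with $c_0\ne0$.
\end{Lemma}
\begin{proof}
Let $L_k=\sup_{\Omega_k}x$. The largest variance of $e\cdot z$ over unit vectors $e$ is comparable to $L_k^2$. So Corollary~\ref{cov}(2) and Lemma~\ref{grad} give, with universal constants,
\[
cL_k^{-2}\le\mu_2(\Omega_k)\le CL_k^{-2},\qquad cL_k\le M_k:=\max u_k\le CL_k .
\]
If $L_k$ has a bounded subsequence, apply Lemma~\ref{stab}. Otherwise $\Omega_k$ tends to the strip, and a subsequence of $u_k$ tends to an odd Lipschitz harmonic function with zero Neumann data. By reflection and Liouville's theorem, it equals $c_0x$.

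It remains to show $c_0\neq0$. The oscillation of $u_k$ on a vertical section is at most $2$. If $u_k$ took both a value above $2$ and a value below $-2$ in $\{x>0\}$, oddness would give four sections of alternating signs, contrary to Courant's theorem. After a change of sign, we thus have $u_k\ge-2$ for $x>0$ and $u_k\le2$ for $x<0$. By the Lipschitz bound, $u_k\ge M_k/2$ on a homothetic copy of $\Omega_k$, with center of homothety at a maximum point and ratio bounded below. For large $k$ this copy lies in $\{x>0\}$. Since $|\Omega_k|\ge L_k$, the divergence theorem gives
\[
\int_{-1}^1\partial_xu_k(0,y)\,dy=\mu_2(\Omega_k)\int_{\Omega_k\cap\{x>0\}}u_k\ge\mu_2(\Omega_k)\,(cM_k-2)\,|\Omega_k|\ge c'>0 .
\]
The left side tends to $2c_0$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
If the theorem fails, there are pairs $(\Omega_k,u_k)$ for which its conclusion fails with $C=k$. Pass to the limit of Lemma~\ref{limit}. It suffices to find fixed independent vectors $b_1,b_2$ such that $u_k$ satisfies \eqref{eq:cone} for all large $k$.

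By Theorem~\ref{thm1}, or by inspection for the strip and in the exceptional case, the limit has the following properties. There is $e$ with $\partial_eu_\infty>0$ in $\Omega_\infty$. The zero set $Z$ of $u_\infty$ in $\overline\Omega_\infty$ is compact and meets the boundary in two points $\pm z$. Near $z$, the function $u_\infty$ is strictly monotone along the boundary. Orient the boundary so that it increases, and let $t_-,t_+$ be the one-sided unit tangents at $z$. They are not opposite, by convexity. Also $e\cdot t_\pm\ge0$, since the trace of $\partial_eu_\infty$ is nonnegative.

We note the following fact.
\begin{enumerate}
\item[$(*)$] If $b\cdot t_-$ and $b\cdot t_+$ are positive, there is $r>0$ such that $\partial_bu_k$ has nonnegative trace on $\partial\Omega_k\cap B_{2r}(z)$, for all large $k$ and for $k=\infty$.
\end{enumerate}
Indeed, limits of supporting lines are supporting lines. So the tangents of $\partial\Omega_k$ near $z$ are close to the cone spanned by $t_-$ and $t_+$. Moreover the extrema of $u_k$ stay away from $z$. By (M), $u_k$ is then monotone along a boundary arc of fixed size near $z$, and by uniform convergence it is nondecreasing there.

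Choose independent vectors $a_1,a_2$ with $a_i\cdot t_\pm>0$, and put $b_i=e+\delta a_i$. For small $\delta>0$ the vectors $b_1,b_2$ are independent, and $b_i\cdot t_\pm>0$. By $(*)$ for $a_i$, the function $\partial_{b_i}u_\infty$ has nonnegative trace in a neighborhood of $z$ that does not depend on $\delta$. Its negative part is $O(\delta)$, and it tends to $\partial_eu_\infty>0$ as $\delta\to0$. By Lemma~\ref{bhp} and the strong maximum principle, it is positive in a fixed neighborhood of $z$ in $\Omega_\infty$ when $\delta$ is small. The same holds near $-z$ by symmetry. The rest of $Z$ is a compact subset of $\Omega_\infty$. We can therefore fix $\delta$ so that $\partial_{b_i}u_\infty>0$ at all points of $\Omega_\infty$ near $Z$, for $i=1,2$.

Now apply $(*)$ to $b_i$, with $r$ small. The functions $\partial_{b_i}u_k$ are uniformly bounded and converge locally uniformly to $\partial_{b_i}u_\infty$. Hence their negative parts tend to zero in $L^2(\Omega_k\cap B_{2r}(z))$, while their values at a fixed point of $\Omega_\infty\cap B_r(z)$ have a positive limit. By Lemma~\ref{bhp}, $\partial_{b_i}u_k\ge0$ in fixed neighborhoods of $\pm z$ for large $k$. Interior convergence gives the same inequality near the rest of $Z$. The nodal line of $u_k$ is connected and contains $0$, so by locally uniform convergence it lies in any given neighborhood of $Z$ for large $k$. This proves \eqref{eq:cone} for $u_k$ and completes the proof.
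\end{proof}

\end{document}
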